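\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\Aut{{\sf Aut}}
\def\re{{\sf Re}\,}
\def\im{{\sf Im}\,}
\def\div{{\sf div}\,}
\def\id{{\sf id}}
\def\d{\partial}
\def\phi{\varphi}
\def\eps{\varepsilon}
\def\1#1{\overline{#1}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[The Greene--Krantz conjecture]{The Greene--Krantz conjecture for convex domains and at boundary points lying on no analytic disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a smoothly bounded convex domain in $\C^n$ with noncompact automorphism group is of finite type at every boundary point. This is the Greene--Krantz conjecture in the convex case, in all dimensions.

For a smoothly bounded pseudoconvex domain satisfying Condition~R, we obtain the same conclusion whenever some orbit accumulates at a point through which no analytic disc in the boundary passes. Nothing is assumed about how the orbit approaches the boundary.

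As an application we obtain a boundary version of Cartan's uniqueness theorem, with $1$-jets, for domains having points of infinite type.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of {\sc H.~Cartan} \cite{Ca35} states that the automorphism group $\Aut(D)$ of a bounded domain $D\subset\C^n$ is a Lie group acting properly on $D$. It is therefore noncompact exactly when some orbit accumulates at a point of $\d D$. Such a point is called a {\em boundary orbit accumulation point}. If it is strictly pseudoconvex, then $D$ is biholomorphic to the ball, by results of {\sc B.~Wong} \cite{Wo77} and {\sc J.-P.~Rosay} \cite{Ro79}. The ellipsoids $\{|z|^{2m}+|w|^2<1\}$ show that weakly pseudoconvex points occur as well. Among domains of {\em finite type} in the sense of \cite{D82}, those with noncompact group were classified by {\sc E.~Bedford} and {\sc S.~Pinchuk} in the pseudoconvex case in $\C^2$ \cite{BP91} and in the convex case in $\C^n$ \cite{BP94}.

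Much less is known about automorphisms at points of {\em infinite type}. For real-analytic Levi-nonflat hypersurfaces in $\C^2$, {\sc P.~Ebenfelt}, {\sc B.~Lamel} and {\sc D.~Zaitsev} \cite{ELZ03} used singular differential equations to show that local automorphisms are determined by finite jets even at such points. The order of the jet can be arbitrarily large (see \cite{Z02}). For bounded domains, points of infinite type arise only when the boundary is not real-analytic, and the central question about them is a conjecture of {\sc R.E.~Greene} and {\sc S.G.~Krantz} \cite{GK93}: {\em every boundary orbit accumulation point of a smoothly bounded pseudoconvex domain is of finite type}. Our first main result proves it for convex domains. Throughout, smooth means $C^\infty$ and $n\ge2$.

\begin{Thm}\label{convex}
Let $D\subset\C^n$ be a bounded convex domain with smooth boundary. If $\Aut(D)$ is not compact, then every point of $\d D$ is of finite type.
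\end{Thm}

The closest earlier result is due to {\sc A.~Zimmer} \cite{Zi17}, who treated convex domains whose orbit accumulation points meet two different closed complex faces, and also the case of nontangential approach. Theorem~\ref{convex} includes the remaining case, in which all orbits tend tangentially to a single face. Convex domains in $\C^2$ are the subject of \cite{Kr16}. For other special classes of boundaries in $\C^2$, see \cite{KK01,KN15}.

Our second main result does not require convexity. Recall that $D$ satisfies {\em Condition~R} if its Bergman projection preserves $C^\infty(\1D)$. This holds when $D$ has a defining function that is plurisubharmonic on the boundary, in particular when $D$ is convex \cite{BS91}. It also holds under Catlin's property (P) \cite{Ca84}.

\begin{Thm}\label{general}
Let $D\subset\C^n$ be a bounded pseudoconvex domain with smooth boundary satisfying Condition~R, and let $p$ be a boundary orbit accumulation point. Suppose that every holomorphic map $g$ from the unit disc into $\d D$ with $g(0)=p$ is constant. Then every point of $\d D$ is of finite type.
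\end{Thm}

We do not prove the conjecture in full. Two cases remain: domains that fail Condition~R, and nonconvex domains all of whose orbit accumulation points lie on analytic discs in the boundary.

The proofs begin, following {\sc S.~Frankel} \cite{Fr89} and \cite{BP91,BP94}, by obtaining an infinitesimal automorphism $X$ as a limit of pulled-back translations (\S\ref{sec-scaling}). In \cite{BP91,BP94}, the analysis of $X$ at its boundary zero rests on a polynomial model of the boundary, which is not available here. We use instead the Bergman kernel, in the spirit of {\sc S.~Bell} and {\sc E.~Ligocka} \cite{BL80}, to show that the $2$-jet of $X$ has a special form regardless of the type (\S\ref{sec-jet}). The flow of $X$ along a suitable orbit is then governed by a differential equation with a regular singularity (\S\ref{sec-ode}). As a result, the flow either contracts at a polynomial rate or has a nonconstant limit. The first alternative forces finite type (\S\ref{sec-finite}). The second produces an analytic disc in the boundary, and for convex domains it is ruled out in \S\ref{sec-convex}.

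We close the introduction with three applications. Theorem~\ref{convex} removes the hypothesis of finite type from the classification in \cite{BP94}:

\begin{Cor}
A smoothly bounded convex domain with noncompact automorphism group is biholomorphic to a domain $\{(z,w)\in\C^{n-1}\times\C: |w|^2+P(z,\bar z)<1\}$, where $P$ is a weighted homogeneous polynomial.
\end{Cor}

If the points of infinite type form a set of two-dimensional Hausdorff measure zero, then the boundary contains no disc, and Condition~R holds by a theorem of {\sc H.~Boas} \cite{Bo88}. Theorem~\ref{general} thus gives the following, which covers isolated points of infinite type.

\begin{Cor}
Let $D\subset\C^n$ be a smoothly bounded pseudoconvex domain. If its set of boundary points of infinite type is nonempty and has two-dimensional Hausdorff measure zero, then $\Aut(D)$ is compact.
\end{Cor}

Finally, the high jet orders of the local theory do not occur globally. Under Condition~R, automorphisms extend to diffeomorphisms of $\1D$ \cite{BL80}, so they have jets at boundary points.

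\begin{Cor}
Let $D$ be smoothly bounded and either convex, or pseudoconvex with Condition~R and without analytic discs in $\d D$. If $\d D$ has a point of infinite type, then automorphisms of $D$ are determined by their $1$-jets at any given point of $\d D$.
\end{Cor}

Indeed, $\Aut(D)$ is then compact. Its inclusion in the diffeomorphism group of $\1D$ is continuous, by the closed graph theorem for Polish groups. Suppose that $g$ has the $1$-jet of the identity at $p$, and let $\Psi$ be the average of the closed subgroup generated by $g$. Then $d\Psi(p)=\id$ and $\Psi\circ g=\Psi$. Hence $g=\id$ near $p$, and so everywhere.

\section{Preliminaries}\label{sec-prelim}

From now on, $D$ is a bounded pseudoconvex domain with smooth boundary $M$ satisfying Condition~R. We fix a defining function $\rho$ with $|\d\rho|$ constant on $M$, and write $\d\rho(v)=\sum\rho_{z_k}v_k$ and $T^c_q=\ker\d\rho(q)$. The distance to $M$ is $\delta$, and $A^\infty$ is the space of holomorphic functions that are smooth on $\1D$. The Jacobian determinant of a map $f$ is $Jf$. The symbol $\lesssim$ denotes an inequality up to a constant factor.

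The points of finite type form an open subset of $M$ \cite{D82}. Through every point of infinite type passes a nonconstant formal holomorphic curve $\Gamma$ such that $\rho\circ\Gamma=0$ as a formal series \cite{FLZ14}.

By \cite{DF77}, there is a continuous function on $\1D$ that vanishes on $M$ and is negative and plurisubharmonic in $D$. Hence a locally uniform limit of holomorphic maps from a connected manifold into $D$ has its image either in $D$ or in $M$. We refer to this as {\em tautness}.

A sequence $(\phi_j)$ in $\Aut(D)$ is called {\em divergent} if $\phi_j$ and $\psi_j:=\phi_j^{-1}$ converge locally uniformly to maps $\phi,\psi\colon D\to M$. In that case $J\phi_j\to0$. By the theorems of Montel and Cartan, every sequence with $\phi_j(z_0)\to M$ has a divergent subsequence.

Let $K$ be the Bergman kernel and $\langle\cdot,\cdot\rangle$ the $L^2$ product. For $\phi\in\Aut(D)$ we have
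\begin{equation}\label{rule}
K(\phi(z),y)\,J\phi(z)=K(z,\phi^{-1}(y))\,\1{J\phi^{-1}(y)}.
\end{equation}
We use the following known facts. For the first three see \cite{BL80,Be81}, and for the last see \cite{Be86,Bo87}.
\begin{enumerate}
\item[(K1)] $K\in C^\infty(\1D\times D)$, and $|K(x,y)|\lesssim\delta(y)^{-N_0}$ for some $N_0$.
\item[(K2)] The functions $K(\cdot,y)$, $y\in D$, span a dense subspace of $A^\infty$. In particular $K(x,\cdot)$ and $K(x',\cdot)$ are linearly independent for $x\ne x'$ in $\1D$.
\item[(K3)] For every $N$ there is $k$ such that $|\langle g,F\rangle|\lesssim\|F\|_{C^k(\1D)}\int_D|g|\,\delta^N$ for all $F\in A^\infty$ and all holomorphic $g\in L^2(D)$.
\item[(K4)] If $p\in M$ is of finite type and $x\in M\setminus\{p\}$, then $K$ is smooth near $(x,p)$ in $\1D\times\1D$.
\end{enumerate}

\begin{Lem}\label{both}
For a divergent sequence, $\phi$ is constant if and only if $\psi$ is constant.
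\end{Lem}

\begin{proof}
Eliminating the Jacobians from \eqref{rule} and passing to the limit gives
\begin{multline*}
K(\phi z,y)K(\phi z',y')K(z,\psi y')K(z',\psi y)\\
=K(\phi z,y')K(\phi z',y)K(z,\psi y)K(z',\psi y').
\end{multline*}
If $\phi$ is constant, the first two factors on each side cancel for generic $y,y'$. Then $K(\cdot,\psi y)$ and $K(\cdot,\psi y')$ are proportional, and $\psi y=\psi y'$ by (K2). The converse is symmetric.
\end{proof}

For a holomorphic vector field $X=\sum X^k\d/\d z_k$, let $X_\tau$ denote the flow of $dz/d\tau=X(z)$, and put
$$L_Xh:=\div(hX)=Xh+h\,\div X.$$
We call $X$ an {\em infinitesimal automorphism} if $X_t$ is defined on $D$ for all real $t$. It is {\em positive} if, moreover, $X\not\equiv0$ and $X_\tau$ maps $D$ into $D$ whenever $\im\tau\ge0$.

\begin{Lem}\label{killing}
An infinitesimal automorphism $X$ satisfies
\begin{equation}\label{skew}
\big(L_XK(\cdot,y)\big)(z)=-\1{\big(L_XK(\cdot,z)\big)(y)}.
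\end{equation}
Its coefficients lie in $A^\infty$, and $\re\d\rho(X)=0$ on $M$.
\end{Lem}

\begin{proof}
To get \eqref{skew}, differentiate \eqref{rule} for $\phi=X_t$ at $t=0$. By (K1) and \eqref{skew}, $L_Xh\in A^\infty$ for every $h$ in the span of the functions $K(\cdot,y)$. By (K2), this span contains $n+1$ functions whose $1$-jets at a given boundary point are independent. Solving a linear system shows that $\div X$ and the $X^k$ are smooth near that point. The last assertion holds because real trajectories do not reach $M$ in finite time.
\end{proof}

Thus the real flow $X_t$ acts smoothly on $\1D$. Its Taylor series at boundary points are formal biholomorphisms, so it preserves the type.

We say that $h\in A^\infty$ has {\em order $\ge1$} at $q\in M$ if $h(q)=0$ and $dh(q)$ vanishes on $T^c_q$. It has {\em order $>1$} if, in addition, $dh(q)=0$ and $d^2h(q)$ vanishes on $T^c_q\times T^c_q$. This corresponds to giving weight $1/2$ to the complex tangential coordinates and weight $1$ to the normal coordinate. For vector fields, these terms apply to each coefficient.

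\section{Infinitesimal automorphisms obtained by scaling}\label{sec-scaling}

We shall only need divergent sequences with the property that
\begin{equation}\label{flat}
\d\rho\ \text{ is constant on }\phi(D)\text{ and on }\psi(D).
\end{equation}
This is trivially true if the limits are constant. It is also true if $D$ is convex. Indeed, for $q\in\phi(D)$ the pluriharmonic function $\re\d\rho(q)(\phi-q)$ attains its maximum $0$. Hence $\phi(D)\subset q+T^c_q$, and the tangent hyperplane at $q$ supports $D$ at every point of $\phi(D)$. The same applies to $\psi$.

Fix a closed ball $B\subset D$, and for $\phi\in\Aut(D)$ put
$$\lambda(\phi):=\max_{z\in B}\|(d\phi(z))^{-1}\|.$$

\begin{Pro}\label{scaling}
Let $(\phi_j)$ be a divergent sequence satisfying \eqref{flat}. Let $\ell$ be the value of $\d\rho$ on $\phi(D)$, let $\nu\in\C^n$ satisfy $\ell(\nu)=i$, and put $c_j=1/\lambda(\phi_j)$. Then a subsequence of the vector fields $X^{(j)}:=c_j(d\phi_j)^{-1}\nu$ converges locally uniformly to a positive infinitesimal automorphism $X$.
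\end{Pro}

\begin{proof}
Put $V_j=c_j(d\phi_j)^{-1}$ and $\mathcal H=\{v\in\C^n:\re\ell(v)<0\}$. We have $c_j\to0$, and the vectors of $\mathcal H$ point into $D$ along $\phi(D)$. So for $(z,v)$ in any compact subset of $D\times\mathcal H$ and for $j$ large, the point
$$f_j(z,tv):=\psi_j\big(\phi_j(z)+c_jtv\big),\qquad 0\le t\le1,$$
is defined. As a function of $t$, it is the trajectory of $V_jv$ starting at $z$.

We first show that $(V_j)$ is locally bounded. Fix $v\in\mathcal H$ and a compact set $E\subset D$. Since $\|V_j\|\le1$ on $B$, we have $|f_j(z,tv)-z|\lesssim t$ on a smaller ball. The maps $f_j$ are uniformly bounded, so the two-constants theorem gives $|f_j(z,tv)-z|\lesssim t^\theta$ near $E$, for some $\theta>0$ and all large $j$. Hence there is $t_0>0$ such that $\|d_zf_j(z,tv)-\id\|\le1/2$ on $E$ for $t\le t_0$. The identity
$$f_j(z,t_0v)-z=\int_0^{t_0}d_zf_j(z,tv)\,V_j(z)v\,dt$$
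now bounds $V_jv$ on $E$. As $\mathcal H$ contains a basis, the claim follows.

After passing to a subsequence, $V_j\to V\not\equiv0$ and $f_j\to f\colon D\times\mathcal H\to\1D$. For small $t$, $f(z,tv)$ is the trajectory of $Vv$ starting at $z$. By tautness, $f$ takes its values in $D$. By Liouville's theorem, $f(z,\cdot)$ is constant on each hyperplane $\{\ell={\rm const}\}\subset\mathcal H$. Thus $Vv=-i\ell(v)X$, where $X=V\nu\not\equiv 0$. It follows that $f(z,v)=X_{-i\ell(v)}(z)$, so that $X_\tau$ maps $D$ into $D$ for $\im\tau>0$.

For small real $t$, the maps $X_{t+i\sigma}$ converge on $B$ to the local flow $X_t$ as $\sigma\downarrow0$. By Vitali's theorem and tautness, they converge on all of $D$ to a self-map of $D$. By the identity theorem, these self-maps satisfy the group law. Hence $X$ is an infinitesimal automorphism, and it is positive.
\end{proof}

\section{The $2$-jet of the limit field along the limit set}\label{sec-jet}

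The fields $X^{(j)}$ converge only in the interior of $D$. The Bergman kernel allows us to deduce from this convergence precise information about $X$ at the boundary.

\begin{Thm}\label{jet}
In the situation of Proposition~$\ref{scaling}$, suppose that $\lambda(\psi_j)/\lambda(\phi_j)\to\beta<\infty$. Then the following hold at every point of $\1{\psi(D)}$.
\begin{enumerate}
\item[(i)] $X$ has order $\ge1$.
\item[(ii)] If $h\in A^\infty$ vanishes on $\psi(D)$, then $Xh$ has order $>1$.
\item[(iii)] If $\beta=0$, then $\div X$ has order $>1$.
\end{enumerate}
In particular, if $\psi\equiv q$, then $X$ has order $>1$ at $q$.
\end{Thm}

\begin{proof}
Write $u_j=J\phi_j$, $v_j=J\psi_j$ and $c_j'=1/\lambda(\psi_j)$, so that $c_j/c_j'\to\beta$. Choose points $a_1,\dots,a_r\in D$ such that the functions $K(\cdot,a_k)$ have no common zero in $\1D$. Let $y_0$ be an interior point of $B$ with $K(y_0,\phi(a_k))\ne0$ for all $k$. Such points are dense in $B$. Put $q=\psi(y_0)$.

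By \eqref{rule},
$$K(\psi_j(x),a_k)\,v_j(x)=K(x,\phi_j(a_k))\,\1{u_j(a_k)}.$$
With (K1), this gives $|v_j(x)|\lesssim\delta(x)^{-N_0}\max_k|u_j(a_k)|$ for all $x\in D$. It also gives $|u_j(a_k)|\lesssim|v_j(y)|$ for $y$ in a small ball $U$ about $y_0$ and $j$ large. Therefore
\begin{equation}\label{distortion}
|v_j(x)/v_j(y)|\lesssim\delta(x)^{-N_0},\qquad x\in D,\ y\in U.
\end{equation}

Let $h=\sum_l\alpha_lK(\cdot,z_l)$ be a finite sum, and define
$$H_j(\zeta):=\sum_l\alpha_l\,\1{\big(L_{X^{(j)}}K(\cdot,\zeta)\big)(z_l)}.$$
This involves only the $1$-jets of $X^{(j)}$ at the points $z_l$. By (K1) and \eqref{skew}, $H_j\in A^\infty$ and
\begin{equation}\label{conv}
H_j\to-L_Xh\quad\text{in }C^\infty(\1D).
\end{equation}

We now compute $H_j$ in another way. Put $y=\phi_j(\zeta)$, and let $F_y\in A^\infty$ be the derivative of $K(\cdot,y)$ in the constant direction $\nu$. We have $K(z,\zeta)=u_j(z)\1{u_j(\zeta)}K(\phi_j(z),y)$, and $X^{(j)}$ is the pull-back of $c_j\nu$. Hence
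$$\big(L_{X^{(j)}}K(\cdot,\zeta)\big)(z)=c_j\,u_j(z)\,\1{u_j(\zeta)}\,F_y(\phi_j(z)).$$
Also $(h\circ\psi_j)\,v_j=\sum_l\alpha_l\1{u_j(z_l)}K(\cdot,\phi_j(z_l))$ and $u_j(\zeta)=1/v_j(y)$. The reproducing property therefore gives
$$H_j(\zeta)=c_j\,\big\langle (h\circ\psi_j)\,v_j/v_j(y),\,F_y\big\rangle.$$
By \eqref{distortion} and (K3),
\begin{equation}\label{small}
|H_j(\zeta)|\le Cc_j\int_D|h\circ\psi_j|\qquad\text{whenever }\phi_j(\zeta)\in U,
\end{equation}
where $C$ does not depend on $h$ or $j$.

Put $\zeta_j=\psi_j(y_0)$. Since $\|d\phi_j\|\le1/c_j'$ on $\psi_j(B)$, the set $\psi_j(B)$ contains a ball about $\zeta_j$ of radius comparable to $c_j'$. So $\delta(\zeta_j)\gtrsim c_j'$. By Taylor's formula for $\rho$, there is $\eps>0$ such that $D$ contains the box
$$\big\{\zeta_j+v+v':\ v\in\ker\d\rho(\zeta_j),\ |v|<\eps\sqrt{c_j'},\ |v'|<\eps c_j'\big\}.$$
The maps $\phi_j$ are uniformly bounded. By the Schwarz lemma, they send these boxes into $U$ once $\eps$ has been decreased, independently of $j$.

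We apply the Cauchy estimates to \eqref{small} on the boxes and use \eqref{conv}. Since $c_j\to0$ and $c_j/\sqrt{c_j'}\to0$, we find that $L_Xh$ has order $\ge1$ at $q$, and that
\begin{equation}\label{weightone}
|d(L_Xh)(q)|+\big|d^2(L_Xh)(q)|_{T^c_q\times T^c_q}\big|\le C'\beta\int_D|h\circ\psi|.
\end{equation}
By (K2), both statements extend to all $h\in A^\infty$.

Taking $h=1$, we see that $\div X$ has order $\ge1$ at $q$, and order $>1$ if $\beta=0$. As $Xh=L_Xh-h\,\div X$, we get (i) at $q$ from the coordinate functions. If $h\circ\psi=0$, then $L_Xh$ has order $>1$ by \eqref{weightone}, and so does $h\,\div X$. This gives (ii) at $q$.

By \eqref{flat}, all three assertions say that certain functions in $A^\infty$, independent of $y_0$, vanish at $\psi(y_0)$. Their compositions with $\psi$ are holomorphic. Hence they vanish on $\psi(D)$ and on its closure. For the last sentence of the theorem, apply (ii) to the functions $z_k-q_k$.
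\end{proof}

\section{Asymptotic behavior of the flow at a singular point}\label{sec-ode}

In this section we prove the following result, in which nothing is assumed about the type of $q$.

\begin{Thm}\label{flow}
Let $X$ be a positive infinitesimal automorphism of order $>1$ at $q\in M$. Then there is $z_1\in D$ such that $X_t(z_1)\to q$ as $t\to\pm\infty$, and the following hold as $t\to+\infty$.
\begin{enumerate}
\item[(i)] $|X_t(z_1)-q|=O(t^{-1+\eps})$ for every $\eps>0$, and $\delta(X_t(z_1))$ is comparable to $t^{-2}$.
\item[(ii)] If a derivative $\d_z^\alpha X_t(z_1)$, $|\alpha|\ge1$, tends to $0$, then it is $O(t^{-\mu})$ for some $\mu>0$.
\item[(iii)] If $v\in T^c_q$ and $d^2X(q)(v,\cdot)=0$, then $dX_t(z_1)e\to v$ for some $e\in\C^n$.
\end{enumerate}
\end{Thm}

Choose affine coordinates $(z,w)\in\C^{n-1}\times\C$ centered at $q$ in which $\rho=-\im w+O_2$. Here $O_k$ denotes a smooth function vanishing to order $k$ at $0$. By hypothesis, the Taylor series of $X$ begins with quadratic terms divisible by $w$.

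By Lemma~\ref{killing}, $2\re\d\rho(X)=a\rho$ with $a$ smooth. Comparing the terms of degree at most two, we obtain
\begin{equation}\label{normal}
X^w=cw^2+O_3,\qquad X^z=w\Lambda z+w^2b+O_3,\qquad a=2c\,\re w+O_2,
\end{equation}
where $c\in\R$, $b\in\C^{n-1}$ and $\Lambda$ is a matrix. Since $iX$ does not point out of $D$, we have $c\ge0$. The next lemma is a rigidity statement of the kind discovered by {\sc D.~Burns} and {\sc S.G.~Krantz} \cite{BK94}.

\begin{Lem}
We have $c>0$.
\end{Lem}

\begin{proof}
For small $r$, the maps $g_\xi(\zeta)=(\zeta\xi,\zeta)$ with $|\xi|<1$ send the disc $\Delta=\{|\zeta-ir|<r\}$ into $D$, and their images cover an open set. Choose $g=g_\xi$ and $\zeta_0\in\Delta$ with $X(g(\zeta_0))\ne0$. For small $s>0$ let $\Delta_s=\{|\zeta-is|\le s/2\}\subset\Delta$.

Suppose that $c=0$. Dilate the coordinates by $1/s$ and multiply time by $s$. As $s\to0$, the dilated domains exhaust $\{\im w>0\}$, and $X$ converges to $(w\Lambda z+w^2b)\,\d/\d z$. The flow of this field is entire and does not change $w$. Hence, for any $R>0$ and all sufficiently small $s$, the point $X_\tau(g(\zeta))\in D$ is defined for $\zeta\in\Delta_s$ and $|\tau|\le R/s$. Composing with the real flow, we see that it is defined whenever $\im\tau\ge-R/s$.

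Let $\chi(t)=\int\widehat\chi(\eta)e^{-i\eta t}\,d\eta$, where $\widehat\chi$ is smooth with compact support in $(2\eta_0,\infty)$ and $\eta_0>0$. The function
$$G(\zeta)=\int_\R\chi(t)\,X_t(g(\zeta))\,dt$$
is bounded and holomorphic on $\Delta$. For $\zeta\in\Delta_s$, moving the contour to $\im t=-R/s$ gives $|G(\zeta)|\le Ce^{-\eta_0R/s}$. The harmonic measure of $\d\Delta_s$ in $\Delta\setminus\Delta_s$ at $\zeta_0$ is at least $c's$. Here $C$ and $c'>0$ do not depend on $R$ or $s$. By the two-constants theorem, $|G(\zeta_0)|\lesssim e^{-c'\eta_0R}$. Since $R$ is arbitrary, $G(\zeta_0)=0$.

Thus the bounded function $t\mapsto X_t(g(\zeta_0))$ has no positive frequencies. It has no negative ones, because it extends boundedly to the upper half-plane. So it is constant, contrary to $X(g(\zeta_0))\ne0$.
\end{proof}

We shall use two standard facts about an equation $\tau y'=Ay+g$ with a constant matrix $A$, considered on a vertical or horizontal half-line going to infinity in the upper half-plane. Both follow from variation of constants on the generalized eigenspaces of $A$. Call a function {\em elementary} if it is a finite linear combination of the functions $\tau^\mu(\log\tau)^k$, with $\mu\in\C$ and integers $k\ge0$.
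\begin{enumerate}
\item[(a)] If $\kappa$ is not the real part of an eigenvalue of $A$, then there is a linear solution operator $g\mapsto y$ that is bounded for the norm $\sup|\tau|^{-\kappa}|\cdot|$. The bound stays uniform as the starting point moves to infinity along the half-line.
\item[(b)] If $g$ is elementary up to $O(|\tau|^\kappa)$, then every solution $y$ is elementary up to $O(|\tau|^{\kappa+\eps})$, for every $\eps>0$.
\end{enumerate}
Let $\mathcal E$ be the algebra of functions that are elementary up to $O(|\tau|^{-N})$ for every $N$. An elementary function that tends to zero contains only terms with $\re\mu<0$. Hence a function in $\mathcal E$ that tends to zero is $O(|\tau|^{-\mu})$ for some $\mu>0$.

\begin{proof}[Proof of Theorem $\ref{flow}$]
Dividing $X$ by $c$, we may assume that $c=1$. The substitution $z=\xi/\tau$, $w=-(1+\omega)/\tau$ transforms the equation of the flow into
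\begin{equation}\label{system}
\tau\xi'=(\id-\Lambda)\xi+b+F,\qquad\tau\omega'=-\omega+G,
\end{equation}
where $F=-\omega\Lambda\xi+(2\omega+\omega^2)b+\tau^2O_3$ and $G=-\omega^2+\tau^2O_3$.

Fix $0<\eta\le1/10$ such that no eigenvalue of $\id-\Lambda$ has real part in $(0,\eta]$. In a region
\begin{equation}\label{region}
|\xi|\le C|\tau|^\eta,\qquad|\omega|\le C|\tau|^{-1/2},
\end{equation}
we have the estimates
\begin{equation}\label{bounds}
\begin{aligned}
F&=O(|\tau|^{-1/2+\eta}),&F_\xi&=O(|\tau|^{-1/2}),&F_\omega&=O(|\tau|^{\eta}),\\
G&=O(|\tau|^{-1+3\eta}),&G_\xi&=O(|\tau|^{-1+2\eta}),&G_\omega&=O(|\tau|^{-1/2}).
\end{aligned}
\end{equation}
For $\tau=i\sigma$ with $\sigma$ large, the points $(z,w)$ corresponding to \eqref{region} lie in $D$. Apply (a) with $\kappa=\eta$ to the first equation and with $\kappa=-1/2$ to the second. By \eqref{bounds} and the contraction principle, \eqref{system} has a solution satisfying \eqref{region} with $C=1$ on $\{i\sigma:\sigma\ge\sigma_0\}$, for $\sigma_0$ large.

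This solution is a trajectory $\gamma$ of $X$ in $D$. Put $z_1=\gamma(i\sigma_0)$. By positivity, $\gamma(\tau)=X_{\tau-i\sigma_0}(z_1)$ is defined for $\im\tau\ge\sigma_0$. Gronwall's inequality along the arcs $|\tau|={\rm const}$ shows that \eqref{region} holds, with a larger $C$, for all large $\tau$ in this half-plane. In particular $X_t(z_1)\to q$ as $t\to\pm\infty$.

From now on, $\tau=t+i\sigma_0$ with $t\to+\infty$. We have $\tau\xi'=(\id-\Lambda)\xi+O(1)$ and $\xi=O(|\tau|^\eta)$. By (a) and the choice of $\eta$, it follows that $\xi=O(|\tau|^\eps)$ for all $\eps>0$. By \eqref{normal},
$$\frac{d}{dt}\log(-\rho(\gamma))=a(\gamma)=-2\,\re\frac1\tau+O(|\tau|^{-3/2}).$$
These two facts prove (i).

Next we show that $\gamma\in\mathcal E$. By Taylor's formula, $F$ and $G$ are polynomials in $\xi$, $\omega$ and $1/\tau$, up to errors of arbitrarily high order in the region \eqref{region}. Suppose that $\xi$ is elementary up to $O(|\tau|^{-N})$ and that $\omega$ is elementary up to $O(|\tau|^{-N-1/2})$, with approximants in such a region. This is true for $N=-\eta$, with zero approximants. By \eqref{bounds}, $F$ and $G$ are then elementary up to $O(|\tau|^{-N-1/2+\eta})$ and $O(|\tau|^{-N-1+2\eta})$, respectively. By (b), the hypothesis holds with $N+1/4$ in place of $N$. Hence $\gamma\in\mathcal E$. By Taylor's formula again, all derivatives of $X$ evaluated along $\gamma$ belong to $\mathcal E$.

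Each derivative $Y=\d_z^\alpha X_t(z_1)$ satisfies a variational equation $Y'=dX(\gamma)Y+g$. Here $g=0$ if $|\alpha|=1$. In general, $g$ is a polynomial in the derivatives of lower positive order, with coefficients in $\mathcal E$. By \eqref{normal} and \eqref{region},
$$dX(\gamma)=\begin{pmatrix}-\Lambda/\tau+O(|\tau|^{-3/2})&O(|\tau|^{-1+\eta})\\ O(|\tau|^{-2+2\eta})&-2/\tau+O(|\tau|^{-3/2})\end{pmatrix}.$$
In the unknown $y=(Y^z,\tau^{1/2}Y^w)$, the equation therefore becomes
\begin{equation}\label{variation}
\tau y'=(A+S)y+\widetilde g,\qquad A=\begin{pmatrix}-\Lambda&0\\0&-3/2\end{pmatrix},
\end{equation}
where $S\in\mathcal E$ and $S=O(|\tau|^{-1/4})$. If $\widetilde g\in\mathcal E$, then every solution has polynomial growth, and repeated application of (b) shows that it lies in $\mathcal E$. By induction on $|\alpha|$, all the derivatives $\d_z^\alpha X_t(z_1)$ lie in $\mathcal E$. This proves (ii).

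Finally, the vector $v$ in (iii) satisfies $Av=0$. We look for a solution of \eqref{variation} with $\widetilde g=0$ in the form $y=v+y_1$, so that $\tau y_1'=Ay_1+S(v+y_1)$. By (a), with a suitable $\kappa\in(-1/4,0)$, and the contraction principle, there is such a solution with $y_1\to0$. The corresponding $Y$ tends to $v$. Like every solution of the homogeneous variational equation, it has the form $dX_t(z_1)e$.
\end{proof}

\section{Finite type in the case of constant limits; proof of Theorem~\ref{general}}\label{sec-finite}

We first show that near a point of infinite type there are large discs through points that approach it tangentially. The computation with the Levi form below is the one familiar from the study of complex curves in pseudoconvex boundaries \cite{BF78}.

\begin{Lem}\label{discs}
Let $p\in M$ be of infinite type. Then there is an integer $m\ge1$ with the following property. Let $\eps>0$, and let $x_t\in D$ satisfy $\delta(x_t)\gtrsim t^{-2}$, $\delta(x_t)\lesssim t^{-2}$ and $|x_t-p|\lesssim t^{-1+\eps/4}$ as $t\to+\infty$, where $\eps<1$. Then for large $t$ there are holomorphic maps $g_t\colon\{|s|<t^{-\eps}\}\to D$ with $g_t(0)=x_t$ and $|g_t^{(m)}(0)|\gtrsim1$.
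\end{Lem}

\begin{proof}
Use affine coordinates centered at $p$ with $\rho=-\im w+O_2$. Let $m$ be the order of vanishing of a nonconstant formal curve through $0$ on which $\rho$ vanishes. Fix an even integer $N\ge6/\eps$. Let $\Gamma$ be a truncation of this curve, of degree at least $m$, such that $\rho\circ\Gamma$ vanishes to order $N$.

Let $v\in T_0M\setminus T^c_0$, and write $\d\rho(\Gamma(s))v=i\kappa(s)e^{i\theta(s)}$, where $\kappa\ne0$ and $\theta$ are smooth and real, and $\theta(0)=0$. The function
$$\rho(\Gamma(s)+\zeta v)=-2\kappa\,\im(\zeta e^{i\theta})+O(|\zeta|^2)+O(|s|^N)$$
defines a pseudoconvex hypersurface near $0$ in $\C^2$. Consider its point above $s$ at which $\re(\zeta e^{i\theta})=u$. There the Levi form, evaluated on the complex tangent vector with first component $1$, equals
$$-2\kappa\,u\,\theta_{s\bar s}+O(u^2+|s|^{N-2}).$$
Taking $u=\pm|s|^{N/2-1}$, we get $\theta_{s\bar s}=O(|s|^{N/2-1})$. Hence $\theta=-\im P+O(|s|^{N/2})$ for a holomorphic polynomial $P$ with $P(0)=0$. The holomorphic vector $v(s)=e^{P(s)}v$ then satisfies
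\begin{equation}\label{untwist}
v(0)=v,\qquad\re\d\rho(\Gamma(s))\,v(s)=O(|s|^{N/2}).
\end{equation}

Apply this to a real basis $v_1,\dots,v_{2n-1}$ of $T_0M$ having no vector in $T^c_0$. Write $x_t=\sum u_kv_k+(0,iy)$ with $u_k$ and $y$ real. Then $|y|\lesssim\delta(x_t)+|x_t|^2$. Set
$$g_t(s)=\Gamma(s)+\sum u_kv_k(s)+(0,iy).$$
Expanding $\rho\circ g_t$ to first order in $(u,y)$ and using \eqref{untwist}, we obtain, for $|s|<t^{-\eps}$,
$$|\rho(g_t(s))-\rho(x_t)|\lesssim|s|^{N/2}+|s|\,(|y|+|x_t|^2)\lesssim t^{-3}+t^{-2-\eps/2}.$$
The right-hand side is $o(\delta(x_t))$, so $g_t$ maps into $D$ for large $t$. Finally, $g_t^{(m)}(0)\to\Gamma^{(m)}(0)\ne0$.
\end{proof}

\begin{Thm}\label{constant}
Let $p$ be a boundary orbit accumulation point. Suppose that the limit $\phi$ of a divergent sequence is constant whenever $p\in\phi(D)$. Then every point of $M$ is of finite type.
\end{Thm}

\begin{proof}
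Choose a divergent sequence with $\phi\equiv p$. By Lemma~\ref{both}, $\psi$ is equal to a constant $q$. We may assume that $\lambda(\psi_j)/\lambda(\phi_j)\to\beta\in[0,\infty]$.

We claim that $\beta>0$. Otherwise, Proposition~\ref{scaling} and Theorem~\ref{jet} give a positive field $X$ such that both $X$ and $\div X$ have order $>1$ at $q$. Along the orbit provided by Theorem~\ref{flow}, we then have $\div X=O(t^{-3/2})$. Consequently
$$JX_t(z_1)=\exp\int_0^t(\div X)(X_{t'}(z_1))\,dt'$$
has a nonzero limit. This is impossible, since $X_t(z_1)\to M$.

We may therefore apply Proposition~\ref{scaling} and Theorem~\ref{jet} to the inverse sequence $(\psi_j)$. We obtain a positive infinitesimal automorphism $X$ of order $>1$ at $p$. Let $z_1$ be given by Theorem~\ref{flow}. Every limit of $X_t$ as $t\to\pm\infty$ takes the value $p$ at $z_1$, and so is constant by hypothesis. Thus
\begin{equation}\label{attract}
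X_t\to p\quad\text{locally uniformly in }D\text{ as }t\to\pm\infty.
\end{equation}

Suppose that $p$ is of infinite type, and let $m$ be as in Lemma~\ref{discs}. By \eqref{attract} and Theorem~\ref{flow}(ii), there is $\mu\in(0,1)$ such that all derivatives of $X_t$ at $z_1$ of orders $1,\dots,m$ are $O(t^{-\mu})$. Choose $\eps<\mu/m$. By Theorem~\ref{flow}(i), Lemma~\ref{discs} applies to $x_t=X_t(z_1)$.

The discs $f_t=X_{-t}\circ g_t$ lie in the bounded domain $D$, and $f_t(0)=z_1$. The Cauchy estimates give $f_t^{(k)}(0)=O(t^{k\eps})$. Applying the chain rule to $g_t=X_t\circ f_t$, we find that $g_t^{(m)}(0)=O(t^{-\mu+m\eps})$, which tends to $0$. This contradicts Lemma~\ref{discs}. Hence $p$ is of finite type.

The last step is in the spirit of \cite{Be87}. Let $I\subset M$ be the set of points of infinite type. It is compact, it is invariant under $X_t$, and it does not contain $p$. Choose $a_1,\dots,a_r\in D$ such that the functions $K(\cdot,a_k)$ have no common zero in $\1D$. For $x\in I$, we obtain from \eqref{rule} by continuity
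$$K(X_t(x),a_k)\,JX_t(x)=K(x,X_{-t}(a_k))\,\1{JX_{-t}(a_k)}.$$
By (K4) and \eqref{attract}, the right-hand side tends to $0$ as $t\to\pm\infty$, uniformly in $x\in I$. Hence $JX_t\to0$ uniformly on $I$, in both directions of time. Since $JX_{-t}(X_t(x))\,JX_t(x)=1$, the set $I$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{general}$]
If a nonconstant holomorphic map $\phi\colon D\to M$ takes the value $p$, then its restriction to a suitable small disc is a nonconstant disc in $M$ centered at $p$. So the hypothesis of Theorem~\ref{constant} is satisfied.
\end{proof}

\section{Exclusion of nonconstant limits in the convex case; proof of Theorem~\ref{convex}}\label{sec-convex}

Convex domains satisfy Condition~R \cite{BS91}. Hence Theorem~\ref{convex} follows from Theorem~\ref{constant} and the next result.

\begin{Thm}
If $D$ is convex, then the limits of every divergent sequence are constant.
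\end{Thm}

\begin{proof}
Suppose not. By Lemma~\ref{both}, both $\phi$ and $\psi$ are nonconstant. After interchanging them if necessary and passing to a subsequence, Proposition~\ref{scaling} and Theorem~\ref{jet} apply. Let $X$ be the resulting positive field.

Let $\mathcal A$ be the real affine span of $\psi(D)$. It is a complex affine subspace of positive dimension, because $\psi$ is holomorphic and nonconstant. As we saw after \eqref{flat}, it lies in a complex tangent hyperplane. Choose affine coordinates $(y,z',w)$ such that $\mathcal A=\{z'=0,\ w=0\}$ and $D\subset\{\im w>0\}$. The variables $z'$ may be absent. Let $\Omega$ be the interior of $\mathcal A\cap\1D$ relative to $\mathcal A$. It is a bounded convex domain, $\1\Omega=\mathcal A\cap\1D\subset M$, and we may assume that $\d\rho=\frac i2\,dw$ on $\1\Omega$.

We claim that $\psi(D)$ has interior points in $\mathcal A$. For $x\in D$ and small $r>0$, let $B_r(x)$ be the set of values $g(r)$, where $g$ ranges over the holomorphic maps of the unit disc into $D$ with $g(0)=x$. These sets are convex, and $\psi_j(B_r(x))=B_r(\psi_j(x))$. For a fixed $x$ and small $r$, the set $B_r(x)$ is a relatively compact neighborhood of $x$ in $D$. It follows that $\psi(\1{B_r(x)})$ is convex. It spans $\mathcal A$ by the identity theorem, and the claim follows.

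Functions in $A^\infty$ are holomorphic on $\Omega$. By Theorem~\ref{jet} and the identity theorem, at every point of $\1\Omega$ the field $X$ has order $\ge1$, and its components $X^{z'}$ and $X^w$ have order $>1$. Put $\varrho=|z'|^2+|w|$. Then, near compact subsets of $\Omega$,
\begin{equation}\label{face}
X^y=b_{z',w}(y)+O(\varrho^{3/2}),\qquad X^{z'}=O(\varrho^{3/2}),\qquad X^w=O(\varrho^{3/2}),
\end{equation}
where
$$b_{z',w}(y):=w\,\d_wX^y(y,0,0)+\tfrac12\,\d^2_{z'}X^y(y,0,0)(z',z').$$
For fixed $(z',w)$, this is a holomorphic vector field on $\Omega$. We shall prove that it vanishes.

We first improve the last estimate in \eqref{face} to $X^w=O(\varrho^2)$. Since $\d\rho$ is constant on $\Omega$, we have $\rho_y=O(\varrho)$, while $\rho_{z'}$ and $\rho_w-i/2$ are $O(\varrho^{1/2})$. So the equation $\re\d\rho(X)=0$ gives $\im X^w=O(\varrho^2)$ on $M$. For fixed $y$, the part of $X^w$ of weight $3/2$ is $w\,l(z')+C(z')$, with $l$ linear and $C$ cubic. It must be real on a hypersurface $\im w=Q(z',\bar z')$, with $Q$ quadratic. The coefficient of $\re w$ shows that $l=0$, and then $C=0$. This proves the improved estimate.

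Fix $(\xi,\omega)$ close to $(0,i)$. By Taylor's formula for $\rho$, the point $(y,\sqrt s\,\xi,s\omega)$ lies in $D$ for {\em all} $y\in\Omega$ and all small $s>0$. For real $\theta$, the maps
$$y\mapsto X_{\theta/s}(y,\sqrt s\,\xi,s\omega)$$
are holomorphic from $\Omega$ into $D$. Let $\Phi_\theta\colon\Omega\to\1D$ be a limit of these maps along some sequence $s\to0$.

In the variables $(y,z'/\sqrt s,w/s)$ and the time $\theta$, the preceding estimates show that the flow has locally bounded velocity. The $y$-component of the velocity is $b_{z'/\sqrt s,\,w/s}(y)+O(\sqrt s)$. Hence, on each compact subset of $\Omega$ and for small $|\theta|$, the map $\Phi_\theta$ takes its values in $\mathcal A$, and
$$\Phi_\theta(y)=y+\theta\,b_{\xi,\omega}(y)+O(\theta^2).$$
By the identity theorem, $\Phi_\theta(\Omega)\subset\1\Omega$. By convexity and the maximum principle, $\Phi_\theta(\Omega)\subset\Omega$ for small $|\theta|$.

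On a fixed small ball and for small $|\theta|$, the $k$-th iterate of $\Phi_{\theta/k}$ converges, as $k\to\infty$, to the flow of $b_{\xi,\omega}$ at time $\theta$. By Montel's theorem and the maximum principle, this local flow extends to self-maps of $\Omega$, for both signs of $\theta$. So $b_{\xi,\omega}$ is an infinitesimal automorphism of $\Omega$.

The infinitesimal automorphisms of the bounded domain $\Omega$ form a real vector space, which contains no complex line by Liouville's theorem. On the other hand, $b_{\xi,\omega}$ depends holomorphically on $(\xi,\omega)$. So the real span of these fields, for $(\xi,\omega)$ near $(0,i)$, is a complex vector space. Hence $b_{\xi,\omega}\equiv0$.

We conclude that $X$ has order $>1$ at every point of $\1\Omega$. In particular $dX=0$ on $\Omega$. Thus $d^2X(v,\cdot)=0$ on $\1\Omega$ for every vector $v$ parallel to $\mathcal A$.

Fix such a vector $v\ne0$, and let $q$ be an extreme point of $\1\Omega$. By Theorem~\ref{flow}, there are $z_1\in D$ and $e\in\C^n$ with $X_t(z_1)\to q$ and $dX_t(z_1)e\to v$. Let $\pi\colon D\to\1D$ be a limit of $X_t$ along a sequence $t\to+\infty$. Then $\pi(z_1)=q$ and $d\pi(z_1)e=v$. Since $\1D$ is convex, for small $r>0$ it contains the two averages
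$$\frac1{2\pi}\int_0^{2\pi}\pi(z_1+re^{i\vartheta}e)\,(1\pm\cos\vartheta)\,d\vartheta=q\pm\frac r2\,v.$$
These points lie in $\mathcal A\cap\1D=\1\Omega$, contrary to the choice of $q$. This completes the proof, and with it the proof of Theorem~\ref{convex}.
\end{proof}

\end{document}
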